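# Well-posedness of the three-dimensional compressible Navier–Stokes equations with bounded density, vacuum and critical velocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and continuous dependence for the barotropic compressible Navier–Stokes equations in $\mathbb R^3$. The initial density is bounded and nonnegative, with no regularity. The initial velocity may lie in the critical space $\dot B^{1/2}_{2,1}$, and the pressure law is any locally Lipschitz function. The density bound fails if the summation index $1$ is increased. The uniqueness theorem holds in every dimension $d\ge2$ and proves the three-dimensional case of a conjecture of Danchin and Mucha.

## 1. Introduction

We study
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-Lu+\nabla P(\rho)=0, \tag{1.1}
$$
where $L=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$. Throughout, $\mu>0$, $\nu:=\lambda+2\mu>0$, and $P$ is locally Lipschitz on $[0,\infty)$. We fix $\rho_\infty\ge0$ and write
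$$\Pi=P(\rho)-P(\rho_\infty),\qquad \dot f=D_tf=\partial_tf+u\cdot\nabla f,\qquad D^1_0=\{v\in L^6(\mathbb R^3):\nabla v\in L^2\}.$$

### 1.1. Known results

*Sobolev densities with vacuum.* Cho, Choe and Kim [3] proved local well-posedness under a compatibility condition. Gong, Li, Liu and Zhang [10], and independently Huang [14], removed that condition. The theorem of [10] assumes $P=a\rho^\gamma$ with $\gamma>1$, $2\mu+3\lambda\ge0$, and
$$\rho_0\ge0,\quad \rho_0-\rho_\infty\in H^1\cap W^{1,q}\ \ (3<q<6),\quad u_0\in D^1_0,\quad \rho_0u_0\in L^2. \tag{1.2}$$
Its lifespan depends on $\|\nabla\rho_0\|_{L^2\cap L^q}$.

*Critical spaces.* The critical Besov theory (see [1, Ch. 10] and [4]) allows $u_0\in\dot B^{3/p-1}_{p,1}$ with $p<6$. It requires a density of regularity $\dot B^{3/p}_{p,1}$, hence continuous, that is bounded away from zero.

*Bounded densities.* Solutions were constructed by Hoff [11], Desjardins [8], and Danchin and Mucha [7]. Uniqueness was known in the following cases.

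- The pressure law is linear [13, 7].
- The density has additional striated regularity, which makes the velocity Lipschitz [6, 15]. See [9] for heat-conducting fluids.
- The domain is $\mathbb T^2$. Danchin and Mucha conjectured that their solutions on $\mathbb T^2$ and $\mathbb T^3$, which have $u_0\in H^1$, are unique for increasing convex pressure laws. Pescatore and Violini [17] recently proved this on $\mathbb T^2$ for $C^1$ pressure laws.

To my knowledge, uniqueness in three dimensions for general bounded densities and $P=a\rho^\gamma$, $\gamma>1$, was open even for smooth $u_0$.

### 1.2. New results

Let $\Omega=\mathbb R^d$ or $\mathbb T^d$, with $d\ge2$. If $\Omega=\mathbb R^d$ and $d\ge3$, put $V=\{v\in L^{2d/(d-2)}:\nabla v\in L^2\}$. Otherwise put $V=H^1(\Omega)$.

**Definition.** Let $T<\infty$, $0\le\rho_0\in L^\infty$ and $m_0\in L^1_{\rm loc}$. A distributional solution of (1.1) on $[0,T)\times\Omega$ with $(\rho,\rho u)|_{t=0}=(\rho_0,m_0)$ is *admissible* if
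$$0\le\rho\in L^\infty_{t,x},\qquad \Pi\in L^\infty_tL^2,\qquad u\in L^2_tV,\qquad \operatorname{div}u\in L^1_tL^\infty,$$
and there are $K>0$ and $\alpha(t)\geq0$ such that, for a.e. $t$,
$$\|\nabla u(t)\|_p\le\alpha(t)+Kp\quad(2\le p<\infty),\qquad\text{with}\quad \int_0^T(\alpha+t\alpha^2)\,dt<\infty. \tag{1.3}$$

An admissible velocity need not be Lipschitz. No energy inequality is assumed.

**Theorem 1 (uniqueness).** *There is at most one admissible solution with given data $(\rho_0,m_0)$. On $\mathbb T^d$ we assume $\rho_0\not\equiv0$.*

For data $(\rho_0,u_0)$ on $\mathbb R^3$ and integers $j\ge0$, define
$$\mathcal K(s)=\inf_{b\in D_0^1}\big(\|\sqrt{\rho_0}\,(u_0-b)\|_2+s\|\nabla b\|_2\big),$$
$$k_j=2^{j/2}\mathcal K(2^{-j}),\qquad c_j=k_j+2^{-j/2},\qquad I_j=(4^{-j-1},4^{-j}].$$
Our only condition on the velocity is $\sum_j k_j<\infty$. For bounded $\rho_0$, **it holds for every $u_0\in\dot B^{1/2}_{2,1}+D^1_0$**, and in particular for $u_0\in H^s$ with $s>1/2$. Indeed, $k_j$ is subadditive in $u_0$. Taking for $b$ either $u_0$ or its part of frequency $\lesssim 2^j$ gives, respectively,
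$$k_j\le2^{-j/2}\|\nabla u_0\|_2,\qquad k_j\le C\sum_{l\in\mathbb Z}2^{-|j-l|/2}\,2^{l/2}\|\dot\Delta_lu_0\|_2. \tag{1.4}$$

**Theorem 2 (well-posedness).** *Let $\Omega=\mathbb R^3$ and $\bar\rho>0$. Assume*
$$0\le\rho_0\le\bar\rho,\qquad \rho_\infty\le\bar\rho,\qquad \|P(\rho_0)-P(\rho_\infty)\|_2\le E,\qquad \sum_jk_j<\infty .$$
*There are $\varepsilon_0,C>0$, depending only on $\mu,\lambda,\bar\rho,E$ and a Lipschitz constant $\ell$ of $P$ on $[0,2\bar\rho]$, with the following property. Choose $N$ with $\sum_{j\ge N}c_j\le\varepsilon_0$, and let $T=4^{-N}$.*

*(a) There is a unique admissible solution on $[0,T)$ with data $(\rho_0,\rho_0u_0)$. For $j\ge N$ it satisfies*
$$\operatorname*{ess\,sup}_{t\in I_j}\Big(t^{1/4}\|\nabla u\|_2+t^{3/4}\|\nabla u\|_6+t^{3/4}\|\sqrt\rho\,\dot u\|_2\Big)+\Big(\int_{I_j}t^{3/2}\|\nabla\dot u\|_2^2\,dt\Big)^{1/2}\le Cc_j. \tag{1.5}$$
*If $X$ is the flow of $u$, then $\frac23\rho_0\le\rho(t,X(t,\cdot))\le\frac32\rho_0$ a.e.*

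*(b) Let $(\rho_0^n,u_0^n)$ satisfy the same hypotheses with the same $P,\rho_\infty,\bar\rho,E,N$. Suppose that $(\rho_0^n,\rho_0^nu_0^n)\to(\rho_0,\rho_0u_0)$ in $L^1_{\rm loc}$ and that*
$$\lim_{i\to\infty}\ \sup_n\sum_{j\ge i}c^n_j=0. \tag{1.6}$$
*Then $(\rho^n,u^n)\to(\rho,u)$ in $L^2_{\rm loc}([0,T]\times\mathbb R^3)$.*

By (1.4), condition (1.6) holds whenever $u_0^n$ converges in $\dot B^{1/2}_{2,1}+D_0^1$. The norm of $L^\infty\times\dot B^{1/2}_{2,1}$ is invariant under $(\rho_0,u_0)\mapsto(\rho_0(\theta\,\cdot),\theta u_0(\theta\,\cdot))$. This is the scaling of (1.1), with $P$ replaced by $\theta^2P$.

**Corollary 3.** *If $u_0\in D_0^1$ in Theorem 2, one can take $T\ge c(1+\|\nabla u_0\|_2)^{-4}$, with $c=c(\mu,\lambda,\bar\rho,E,\ell)>0$. Under the hypotheses of [10], our solution coincides with the solution of [10] on their common interval. Moreover $\nabla\rho\in L^\infty(0,T;L^2\cap L^q)$, although $T$ does not depend on $\nabla\rho_0$.*

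**Corollary 4 (the Danchin–Mucha conjecture).** *Let $\Omega=\mathbb T^2$ or $\mathbb T^3$, and $\rho_0\not\equiv0$. For every locally Lipschitz $P$, solutions are unique in the class of [7], that is, among solutions with*
$$0\le\rho\in L^\infty_{t,x},\quad u\in L^\infty_tH^1,\quad \sqrt\rho\,\dot u,\ \sqrt t\,\nabla\dot u\in L^2_{t,x},\quad \rho\dot u=Lu-\nabla P(\rho).$$

**Proposition 5 (sharpness).** *Let $P$ also be smooth on $(0,\infty)$, and let $r>1$. There are Schwartz fields $u_0^n\to0$ in $B^{1/2}_{2,r}(\mathbb R^3)$ and times $t_n\to0$ such that the smooth solutions with data $(1,u_0^n)$ exist on $[0,t_n]$ and satisfy $\|\rho^n(t_n)\|_\infty\to\infty$.*

Thus Theorem 2 removes all density regularity from (1.2), and lowers the velocity regularity by half a derivative, to the scaling limit. Its density bound fails for $u_0\in H^{1/2}$.

Two earlier results have features that ours do not cover. The two-dimensional theorem of [17] needs higher regularity of only one of the two solutions. The theory for regular positive densities allows $L^p$-based velocity spaces with $p>2$.

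### 1.3. Method and credit

The main new idea is in the uniqueness proof. Let $F_1,F_2$ be the deformation gradients of two flows, and let $M=F_2F_1^{-1}$. We measure the distance between the solutions by
$$\|M-I\|_2^2+\|M^{-1}-I\|_2^2.$$
These matrices may be unbounded. However, when both are used, every error term in the energy estimate is at most quadratic, in any dimension. A truncation argument in the spirit of Yudovich [20] then closes the estimate.

Lagrangian coordinates were used for uniqueness in [13, 4, 6], and [17] compares flows and their Jacobians. The existence proof uses Hoff's effective flux and material derivative estimates [11]. Splitting $u$ into solutions of a linear equation and interpolating goes back to Hoff [12]. At critical regularity this was done for incompressible flow by Zhang [21] and Danchin [5], and for pressureless flow in [19]. Proposition 5 uses the modified logarithm of the density from [8]. For other norm inflation results see [2].

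### 1.4. Notation and elliptic estimates

We write $(\nabla v)_{ik}=\partial_kv_i$ and $S(G)=\mu G+(\lambda+\mu)(\operatorname{tr}G)I$, so that $Lv=\operatorname{div}S(\nabla v)$. By Plancherel's theorem,
$$\mathcal B(v):=\int S(\nabla v):\nabla v\ \ge\ \min(\mu,\nu)\|\nabla v\|_2^2\qquad(v\in V). \tag{1.7}$$
We let $0\le\chi_R\le1$ be a standard cutoff equal to $1$ on $B_R$, with $\chi_R\equiv1$ on the torus. Then $\chi_Rv\to v$ in $V$.

The equation $\rho\dot u=Lu-\nabla\Pi$ gives
$$\nabla u=H+\nu^{-1}\nabla^2\Delta^{-1}\Pi,\qquad H:=\nabla L^{-1}(\rho\dot u). \tag{1.8}$$
On $\mathbb R^3$, $\mathbb T^3$ and $\mathbb T^2$ we have
$$\|\nabla L^{-1}f\|_\infty\le C\|f\|_2^{1/2}\|f\|_6^{1/2},\qquad \|\nabla^2\Delta^{-1}f\|_p\le Cp\,\|f\|_{L^2\cap L^\infty}\quad(2\le p<\infty). \tag{1.9}$$
The first bound follows by splitting the kernel, which is $O(|x|^{1-d})$, into near and far parts. It also holds for $\nabla\Delta^{-1}$. The second is the Calderón–Zygmund inequality.

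## 2. Proof of Theorem 1

In this section, constants depend only on $d,\mu,\lambda,P,\rho_\infty,T$ and the bounds in the definition of admissibility.

### 2.1. Lagrangian coordinates

Let $(\rho,u)$ be admissible. By (1.3) and Chebyshev's inequality, $|\{|\nabla u|>e(\alpha+Kp)\}|\le e^{-p}$ for $p\ge2$. Hence $g=(|\nabla u|-e(\alpha+2K))_+$ satisfies
$$|\nabla u|\le e(\alpha+2K)+g,\qquad |\{g(t)>s\}|\le e^{-s/(eK)},\qquad \|g(t)\|_p\le Cp\quad(p\ge1). \tag{2.1}$$

We use the following bound twice. Suppose $h\ge0$ and $\|h(t)\|_p\le K'p$ for all $p\ge1$. Then, for $1\le q\le4d$ and $t\le(8deK')^{-1}$,
$$\Big\|\exp\Big(\int_0^th\,ds\Big)-1\Big\|_q\le\sum_{k\ge1}\frac{(tK'kq)^k}{k!}\le\sum_{k\ge1}(eqK't)^k\le 8deK't. \tag{2.2}$$

Sobolev's inequality gives $u\in L^1_tL^\infty$. Morrey's inequality with $p=2d+\log(1/|x-x'|)$ gives
$$|u(t,x)-u(t,x')|\le C(1+\alpha(t))\,|x-x'|\log\frac e{|x-x'|}\qquad(|x-x'|\le1). \tag{2.3}$$
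By Osgood's theorem [1, Ch. 3], $u$ has a unique flow $X(t,\cdot)$, consisting of homeomorphisms. Define
$$v=u\circ X,\qquad G=(\nabla u)\circ X,\qquad \partial_tF=GF,\quad F(0)=I,\qquad J=\det F.$$
The next proof shows in particular that $G$ and $F$ are well defined almost everywhere.

**Lemma 6.** *There is $T_1>0$, depending only on the admissibility bounds, such that the following hold for $t<\min(T,T_1)$.*

1. *$C^{-1}\le J\le C$, $\int f\,dx=\int (f\circ X)J\,dy$ for $f\in L^1$, and $\nabla v=GF$.*
2. *If $w\in H^1_{\rm loc}$, then $\nabla(w\circ X^{-1})=(\nabla w\,F^{-1})\circ X^{-1}$.*
3. *$J\,(\rho\circ X)=\rho_0$. Moreover, in distributions and with initial value $m_0$,*
$$\partial_t(\rho_0v)=\operatorname{div}(\tau F^{-T}),\qquad \tau:=JS(G)-J\big(P(\rho_0/J)-P(\rho_\infty)\big)I. \tag{2.4}$$

*Proof.* Let $u^\epsilon,g^\epsilon$ be spatial mollifications of $u,g$. Let $X^\epsilon$ be the flow of $u^\epsilon$, and put $G^\epsilon=(\nabla u^\epsilon)\circ X^\epsilon$, $F^\epsilon=\nabla X^\epsilon$ and $J^\epsilon=\det F^\epsilon$. By (2.3) and Osgood's lemma, $X^\epsilon\to X$ uniformly. Also $|X^\epsilon-y|\le C$, and the bound on $\operatorname{div}u$ gives $C^{-1}\le J^\epsilon\le C$.

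It follows that composition with $X^\epsilon$, and with $X$, is uniformly bounded on every $L^p$. Approximation by continuous functions then shows that
$$f^\epsilon\to f\text{ in }L^2_tL^2_{\rm loc}\quad\Longrightarrow\quad f^\epsilon\circ X^\epsilon\to f\circ X\text{ in }L^2_tL^2_{\rm loc}. \tag{2.5}$$
In particular, along a subsequence, $G^\epsilon(\cdot,y)\to G(\cdot,y)$ in $L^2(0,T)$ for a.e. $y$. Since $\partial_tF^\epsilon=G^\epsilon F^\epsilon$, we get $(F^\epsilon)^{\pm1}\to F^{\pm1}$ and $J^\epsilon\to J$ uniformly in $t$, for a.e. $y$.

By (2.1), $|(F^\epsilon)^{\pm1}|\le C\exp\int_0^tg^\epsilon\circ X^\epsilon\,ds$. By (2.2), these matrices are bounded in $L^\infty(0,T_1;L^{4d}_{\rm loc})$ for a suitable $T_1$. They therefore converge in $L^2_{\rm loc}$, both for each $t$ and in space-time.

Assertion 1 follows by passing to the limit in the change of variables formula and in $\nabla(u^\epsilon\circ X^\epsilon)=G^\epsilon F^\epsilon$. For assertion 2, let $\phi\in C_c^\infty$ and pass to the limit in
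$$\int w\otimes\big((\nabla\phi)\circ X^\epsilon\big)J^\epsilon\,dy=-\int(\phi\circ X^\epsilon)\,\nabla w\,(F^\epsilon)^{-1}J^\epsilon\,dy.$$

For assertion 3, take a test function $\phi(t,y)$ and define $\varphi$ by $\varphi(t,X^\epsilon(t,y))=\phi(t,y)$. Then $\varphi$ has compact support, $\varphi$ and $\nabla\varphi$ are continuous, and $\partial_t\varphi\in L^2$. So $\varphi$ may be used in the weak form of (1.1). We have
$$(\nabla\varphi)\circ X^\epsilon=\nabla\phi\,(F^\epsilon)^{-1},\qquad (D_t\varphi)\circ X^\epsilon=\partial_t\phi+\nabla\phi\,(F^\epsilon)^{-1}\big((u-u^\epsilon)\circ X^\epsilon\big).$$
Put $q=2d/(d-1)$. In either equation, the contribution of the last term is at most
$$C\,\big\|1+|u|\big\|_{L^2_tL^q}\,\|(F^\epsilon)^{-1}\|_{L^\infty_tL^d}\,\|u-u^\epsilon\|_{L^2_tL^q}\longrightarrow0,$$
where all norms are taken on a fixed bounded set. After the change of variables $x=X^\epsilon(t,y)$, the other terms converge by (2.5). The mass equation becomes $\partial_t(J\,\rho\circ X)=0$ with initial value $\rho_0$, and the momentum equation becomes (2.4). ∎

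### 2.2. Comparison of two solutions

Take two admissible solutions with the same data, and index the objects above by $i=1,2$. Set
$$w=v_2-v_1,\qquad \Sigma=\tau_2F_2^{-T}-\tau_1F_1^{-T},\qquad M=F_2F_1^{-1},$$
$$A=M-I,\qquad B=M^{-1}-I,\qquad Q=(|A|^2+|B|^2)^{1/2},$$
$$Z=\nabla w\,F_2^{-1}=G_2-G_1M^{-1},\qquad \Gamma=1+|G_1|+|G_2|.$$
From $\partial_tF_i=G_iF_i$ we obtain
$$
\begin{aligned}
G_2-G_1&=Z+G_1B,\\
\partial_tA&=G_2M-MG_1=(G_2-G_1)+G_2A-AG_1,\\
\partial_tB&=G_1M^{-1}-M^{-1}G_2=-(G_2-G_1)+G_1B-BG_2 .
\end{aligned} \tag{2.6}
$$

**Step 1: integrability.** Put $h=g_1\circ X_1+g_2\circ X_2$. By (2.1) and Lemma 6, there is $\beta(t)\ge1$ such that
$$\Gamma\le\beta+h,\qquad \int_0^T(\beta+t\beta^2)\,dt\le C,\qquad |\{h(t)>s\}|\le Ce^{-cs},\qquad\|h(t)\|_p\le Cp.$$
Let $m=\exp(\int_0^th\,ds)-1$. After decreasing $T_1$, (2.2) gives $\|m(t)\|_2+\|m(t)\|_4\le Ct$. Also
$$|F_i^{\pm1}|+|M^{\pm1}|+Q\le C(1+m).$$
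We have $G_i,\tau_i\in L^2_{t,y}$ and $|G_i|+|\tau_i|\le C\Gamma$. Furthermore,
$$\|\Gamma m\|_2\le\beta\|m\|_2+\|h\|_4\|m\|_4\le Ct\beta\in L^2(0,T_1).$$
Consequently $\nabla w$, $\Sigma$, $Z$, $\partial_tA$ and $\partial_tB$ all belong to $L^2_{t,y}$. In particular $w\in L^2_tV$, and $A,B\in H^1_tL^2$ vanish at $t=0$.

Put $f(t)=\|Q(t)\|_2$. For $\Lambda\ge1$,
$$\|h1_{\{h>\Lambda\}}Q\|_2\le C\|h1_{\{h>\Lambda\}}\|_2+C\|h1_{\{h>\Lambda\}}\|_4\|m\|_4\le Ce^{-c\Lambda}.$$
Therefore
$$\|\Gamma Q\|_2^2\le C(\beta^2+\Lambda^2)f^2+Ce^{-c\Lambda}. \tag{2.7}$$
The right side is integrable in time, because $f^2\le Ct$.

**Step 2: an energy inequality.** Extend $w$ and $\Sigma$ by zero to $t<0$. Since the data agree, $\partial_t(\rho_0w)=\operatorname{div}\Sigma$ on $(-\infty,T_1)\times\Omega$. Mollify in time with a kernel supported in $(0,\delta)$, and test with $\chi_Rw_\delta$. This gives
$$\frac12\int\chi_R\rho_0|w_\delta(t)|^2+\int_0^t\!\!\int\Sigma_\delta:\nabla(\chi_Rw_\delta)=0.$$
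Drop the first term, let $R\to\infty$, and then let $\delta\to0$. We obtain
$$\int_0^t\!\!\int\Sigma:\nabla w\le0. \tag{2.8}$$

**Step 3: coercivity.** Since $\nabla w=ZF_2$,
$$\Sigma:\nabla w=\tau_2:Z-\tau_1:(ZM)=(\tau_2-\tau_1):Z-\tau_1:(ZA).$$
We have $|J_2-J_1|\le C|A|$. For $|A|\le1$ this follows from $J_2/J_1=\det(I+A)$, and for $|A|>1$ it follows from $J_i\le C$.

The map $J\mapsto J(P(\rho_0/J)-P(\rho_\infty))$ is Lipschitz on $[C^{-1},C]$, uniformly in $y$. Together with the first line of (2.6), this gives $|\tau_2-\tau_1-J_2S(Z)|\le C\Gamma Q$. Hence
$$\Sigma:\nabla w\ge J_2\,S(Z):Z-C\,\Gamma Q\,|Z|. \tag{2.9}$$

By Lemma 6, for a.e. $t$ the field $W=w\circ X_2^{-1}$ belongs to $V$, and $\nabla W=Z\circ X_2^{-1}$. So (1.7) gives
$$\int J_2S(Z):Z\,dy=\mathcal B(W)\ge c\|Z\|_2^2.$$
With (2.8) and (2.9), this yields $\int_0^t\|Z\|_2^2\le C\int_0^t\|\Gamma Q\|_2^2$. By (2.6), $|\partial_tA|+|\partial_tB|\le C(|Z|+\Gamma Q)$. Thus
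$$\mathcal I(t):=\int_0^t\big(\|\partial_tA\|_2^2+\|\partial_tB\|_2^2\big)\,ds\le C\int_0^t\|\Gamma Q\|_2^2\,ds. \tag{2.10}$$

**Step 4: Gronwall's lemma.** Let
$$\mathcal R(t)=e^{-c\Lambda}+\int_0^t(\beta^2+\Lambda^2)f^2\,ds,$$
with $c$ as in (2.7). By (2.7) and (2.10), $\mathcal I\le C\mathcal R$. Since $f(0)=0$ and $\int_0^t|f'|^2\le\mathcal I$, we have both
$$f^2\le t\,\mathcal I\le Ct\,\mathcal R\qquad\text{and}\qquad \Lambda f^2=2\Lambda\int_0^tff'\le\Lambda^2\int_0^tf^2+\mathcal I\le C\mathcal R.$$
Therefore $\mathcal R'\le C(t\beta^2+\Lambda)\mathcal R$, and so
$$\mathcal R(t)\le Ce^{(Ct-c)\Lambda},$$
with constants independent of $\Lambda$. Let $\Lambda\to\infty$. On $[0,t_*]$, where $t_*=\min(T_1,c/(2C))$, we find $A=B=0$ and $Z=0$. Hence $\nabla w=0$.

On $\mathbb R^d$ this gives $w=0$, because $w\in V$. On $\mathbb T^d$, (2.4) gives $\int\rho_0w\,dy=0$, so again $w=0$. Thus $X_1=X_2$ and $J_1=J_2$. It follows that $u_1=u_2$ and $\rho_1=\rho_2$ on $[0,t_*]$.

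For a.e. $t_0$, an admissible solution restricts to an admissible solution on $[t_0,T)$, with data $(\rho,\rho u)(t_0)$ and no larger bounds. The step $t_*$ is therefore uniform, and finitely many repetitions prove Theorem 1. ∎

## 3. Estimates for smooth solutions

In Sections 3 and 4, $\Omega=\mathbb R^3$. Call a solution *smooth* if $P$ is smooth on $(0,\infty)$, $\rho_\infty>0$, $\inf\rho>0$, and $(\rho-\rho_\infty,u)\in C_tH^m$ for every $m$.

We use the classical local theory [16, 18]; see also [1, Ch. 10]. Data of this type generate a unique maximal smooth solution on an interval $[0,T^*)$. If $T^*<\infty$, then $\|(\rho-\rho_\infty,u)\|_{H^3}+\|1/\rho\|_\infty$ is unbounded on $[0,T^*)$. No sign condition on $P'$ is needed.

In this section the data are smooth and satisfy the bounds of Theorem 2. Unless stated otherwise, $C$ depends only on $\mu,\lambda,\bar\rho,E,\ell$.

**Lemma 7.** *Suppose $k_j\le1$ for $j\ge N$. Let $(\rho,u)$ be smooth on $[0,T']$, with $T'\le4^{-N}$, and assume*
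$$\rho\le2\bar\rho,\qquad\int_0^{T'}\|\nabla u\|_3^2\,dt\le1. \tag{3.1}$$
*Then $\|\Pi\|_{L^2\cap L^\infty}\le C$, and (1.5) holds with $I_j$ replaced by $I_j'=I_j\cap(0,T']$. With $\alpha=\|H\|_2+\|H\|_\infty$ we also have*
$$\|\nabla u\|_p\le\alpha+Cp\quad(2\le p<\infty),\qquad\|\operatorname{div}u\|_\infty\le C(1+\alpha), \tag{3.2}$$
$$\int_{I_j'}(1+\alpha)\,dt\le Cc_j,\qquad\int_{I_j'}\big(t\alpha^2+\|\nabla u\|_2\|\nabla u\|_6\big)\,dt\le Cc_j^2. \tag{3.3}$$

*Proof.* We have $|\Pi|\le C$ and $|\dot\Pi|=|\rho P'(\rho)\operatorname{div}u|\le C|\nabla u|$. For $\kappa\in\{0,1\}$, consider the linear parabolic system
$$\rho\dot v=\operatorname{div}\sigma,\qquad\sigma=S(\nabla v)-\kappa\Pi I, \tag{3.4}$$
with data in $\bigcap_mH^m$. Put
$$e_0=\|\sqrt\rho\, v\|_2^2,\qquad e_1=\mathcal B(v),\qquad e_2=\|\sqrt\rho\,\dot v\|_2^2,\qquad e_3=\mathcal B(\dot v).$$
Elliptic regularity gives
$$\|\nabla v\|_6\le Ce_2^{1/2}+C\kappa\|\Pi\|_6. \tag{3.5}$$
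Test (3.4) with $v$ and with $\dot v$, using $D_t\nabla v=\nabla\dot v-\nabla v\nabla u$. This gives
$$\tfrac12e_0'+e_1=\kappa\int\Pi\operatorname{div}v, \tag{3.6}$$
$$\frac d{dt}\Big(\tfrac12e_1-\kappa\int\Pi\operatorname{div}v\Big)+e_2\le C\int|\nabla u||\nabla v|(|\nabla v|+\kappa). \tag{3.7}$$
Applying $\partial_t+\operatorname{div}(u\,\cdot)$ to each component of (3.4) gives
$$\rho D_t\dot v=\operatorname{div}\big(\dot\sigma+\sigma\operatorname{div}u-\sigma(\nabla u)^T\big)=L\dot v+\operatorname{div}\mathcal E,\qquad|\mathcal E|\le C|\nabla u|(|\nabla v|+\kappa).$$
Testing this with $\dot v$, we get
$$e_2'+e_3\le C\|\nabla u\|_3^2\|\nabla v\|_6^2+C\kappa\|\nabla u\|_2^2. \tag{3.8}$$

Write $u=U+z$. Here $U$ solves (3.4) with $\kappa=0$ and $U(0)=u_0$, while $z$ solves (3.4) with $\kappa=1$ and $z(0)=0$.

*The part $U$.* For $\kappa=0$, use $\int|\nabla u||\nabla v|^2\le\|\nabla u\|_3\|\nabla v\|_2\|\nabla v\|_6$. Then (3.5)–(3.8) give
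$$e_k'+e_{k+1}\le C\|\nabla u\|_3^2\,e_k\qquad(k=0,1,2).$$
Multiply by $t^{k-l}$, apply Gronwall's lemma with (3.1), and argue by induction on $k$. For $l\in\{0,1\}$ and $l\le k\le2$ we obtain
$$t^{k-l}e_k(t)+\int_0^ts^{k-l}e_{k+1}\,ds\le Ce_l(0).$$
Apply this with $l=0$ to the solution with datum $u_0-b$, and with $l=1$ to the solution with datum $b$. Their sum is $U$, whatever $b$ is.

Since $\inf\rho_0>0$, every competitor $b$ of finite cost in $\mathcal K$ lies in $H^1$. So the infimum may be taken over $b\in\bigcap_mH^m$. Minimizing over $b$, we find for $v=U$ that
$$\sup_{I_j'}\,(te_1+t^2e_2)+\int_{I_j'}t^2e_3\,dt\le C\mathcal K(2^{-j})^2=C2^{-j}k_j^2 .$$
With (3.5), this is (1.5) for $U$, with $k_j$ in place of $c_j$. In particular $\|\nabla U\|_2\le Ct^{-1/4}$.

*The pressure.* By (3.6), $\int_0^t\|\nabla z\|_2^2\le C\int_0^t\|\Pi\|_2^2$. Also
$$\frac d{dt}\|\Pi\|_2^2=\int(2\Pi\dot\Pi+\Pi^2\operatorname{div}u)\le C\|\nabla u\|_2\|\Pi\|_2 .$$
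Gronwall's lemma gives $\sup_t\|\Pi\|_2^2+\int_0^{T'}\|\nabla u\|_2^2\le C$.

*The part $z$.* Now take $v=z$. For a suitable constant $C_1$, the quantity $Y=\frac12e_1-\int\Pi\operatorname{div}z+C_1$ is comparable to $1+e_1$. By (3.5), (3.7) and (3.8),
$$Y'+\tfrac12e_2\le C(1+\|\nabla u\|_3^2)Y+C\|\nabla u\|_2^2,$$
$$e_2'+e_3\le C\|\nabla u\|_3^2(1+e_2)+C\|\nabla u\|_2^2.$$
Hence $\sup_t(e_1+te_2)+\int_0^{T'}(e_2+te_3)\,dt\le C$. This is (1.5) for $z$, with $2^{-j/2}$ in place of $c_j$. Adding the two parts proves (1.5).

Finally, (3.2) follows from (1.8) and (1.9). Since $c_j\ge2^{-j/2}$, (1.5) and (1.9) give
$$\int_{I_j'}(1+\alpha)^2\le C\int_{I_j'}\big(1+\|\nabla u\|_2^2+\|\sqrt\rho\,\dot u\|_2\|\nabla\dot u\|_2\big)\le C4^jc_j^2 .$$
Together with (1.5), this implies (3.3). ∎

We record the interpolation inequality
$$\|\nabla u\|_3^2+\|u\|_\infty^2\le C\|\nabla u\|_2\|\nabla u\|_6. \tag{3.9}$$

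**Lemma 8.** *Suppose $k_j\le1$ for $j\ge N$, and (3.1) holds for every $T'<\min(T^*,4^{-N})$. Then $T^*>4^{-N}$.*

*Proof.* For $2\le p\le6$, elliptic regularity gives $\|\nabla^2u\|_p\le C(\|\rho\dot u\|_p+\|\nabla\rho\|_p)$. Differentiate the mass equation, and apply the standard logarithmic estimate for singular integrals to (1.8). For $3<q\le6$ we get
$$
\begin{aligned}
\frac d{dt}\|\nabla\rho\|_p&\le C(1+\|\nabla u\|_\infty)\|\nabla\rho\|_p+C\|\rho\dot u\|_p,\\
\|\nabla u\|_\infty&\le\alpha+C_q\log(e+\|\nabla\rho\|_q).
\end{aligned} \tag{3.10}
$$

Suppose $T^*\le4^{-N}$. We work on $[T^*/2,T^*)$ and allow constants to depend on the solution. By Lemma 7, $1/\rho$ and $u$ are bounded, and $\rho\dot u\in L^2_t(L^2\cap L^6)$. Apply (3.10) with $p=q=6$, and then with $p=2$. This gives
$$\nabla\rho\in L^\infty_t(L^2\cap L^6),\qquad\nabla u\in L^1_tL^\infty,\qquad\nabla^2u\in L^2_tL^3.$$

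Let
$$Y=\|\rho-\rho_\infty\|_{H^3}^2+\|\sqrt\rho\, u\|_2^2+\sum_{|\xi|\le2}\mathcal B(\partial^\xi u).$$
It is comparable to the squared $H^3$ norm of the solution. The Moser product estimates give
$$\frac d{dt}\|\rho-\rho_\infty\|_{H^3}\le C\|\nabla u\|_\infty Y^{1/2}+C\|\nabla u\|_{H^3},$$
$$\|u\cdot\nabla u+\rho^{-1}\nabla P(\rho)\|_{H^2}\le CY^{1/2}.$$
For $|\xi|\le2$ and any $\delta>0$,
$$
\begin{aligned}
\|[\partial^\xi,\rho^{-1}]Lu\|_2&\le C\|\nabla\rho\|_6\|\nabla^2u\|_{W^{1,3}}+C\|\nabla^2(\rho^{-1})\|_6\|\nabla^2u\|_3\\
&\le\delta\|\nabla^2u\|_{H^2}+C_\delta(1+\|\nabla^2u\|_3)Y^{1/2}.
\end{aligned}
$$
Apply $\partial^\xi$ to $\partial_tu-\rho^{-1}Lu=-u\cdot\nabla u-\rho^{-1}\nabla P(\rho)$, test with $-L\partial^\xi u$, and sum over $\xi$. The dissipation controls $\|\nabla^2u\|_{H^2}^2$. Adding the density estimate and (3.6) for $v=u$, we obtain
$$Y'\le C(1+\|\nabla u\|_\infty+\|\nabla^2u\|_3^2)\,Y.$$
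Thus $Y$ stays bounded, which contradicts the maximality of $T^*$. ∎

**Lemma 9.** *There is $\varepsilon_1=\varepsilon_1(\mu,\lambda,\bar\rho,E,\ell)\in(0,1]$ such that, if $\sum_{j\ge N}c_j\le\varepsilon_1$, then $T^*>T:=4^{-N}$. The conclusions of Lemma 7 hold on $[0,T]$, and $\int_0^T\|\operatorname{div}u\|_\infty\,dt\le\log\frac32$.*

*Proof.* As long as (3.1) holds, (3.2), (3.3) and (3.9) give
$$\int\|\nabla u\|_3^2\,dt\le C\varepsilon_1^2\le\tfrac12,\qquad\int\|\operatorname{div}u\|_\infty\,dt\le C\varepsilon_1\le\log\tfrac32,$$
provided $\varepsilon_1$ is small. The second bound gives $\rho\le\frac32\bar\rho$. Both conditions in (3.1) are thus strictly improved. A continuity argument and Lemma 8 finish the proof. ∎

## 4. Proof of Theorem 2

Take $\varepsilon_1$ from Lemma 9 with $E+1$ in place of $E$, and set $\varepsilon_0=\varepsilon_1/3$.

### 4.1. Approximation of the data

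Let $\omega_j=\mathcal K(2^{-j})+2^{-j}=2^{-j/2}c_j$. By the definition of $\mathcal K$, the sequence $\omega_j$ decreases to zero, while $2^j\omega_j$ is nondecreasing. Choose $b_j\in D_0^1$ with
$$\|\sqrt{\rho_0}(u_0-b_j)\|_2+2^{-j}\|\nabla b_j\|_2<\omega_j.$$
Fix $n$. Then
$$\|\sqrt{\rho_0}(b_n-b_j)\|_2+2^{-j}\|\nabla b_j\|_2<2\omega_j\qquad(0\le j\le n). \tag{4.1}$$
Multiply $b_0,\dots,b_n$ by one cutoff of large radius, and then mollify. This gives $\tilde b_j\in C_c^\infty$ that still satisfy the finitely many strict inequalities (4.1), with $\|\tilde b_n-b_n\|_6\le1/n$. Put $u_0^n=\tilde b_n$.

Take $R\ge n$ so large that $B_R$ contains all their supports. Let $\tilde\rho=\rho_0$ on $B_R$ and $\tilde\rho=\rho_\infty$ outside. With a mollifier $\eta_\delta$, set
$$\rho_0^n=(1-\delta)\,\eta_\delta*\tilde\rho+\delta\bar\rho,\qquad\rho_\infty^n=(1-\delta)\rho_\infty+\delta\bar\rho.$$
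Extend $P|_{[0,2\bar\rho]}$ continuously by constants, and mollify at scale $\delta$ to obtain $P_n$. Its Lipschitz constant is at most $\ell$.

We have $\delta\bar\rho\le\rho_0^n\le\bar\rho$ and $\rho_0^n-\rho_\infty^n\in C_c^\infty$. For small $\delta\le1/n$, dominated convergence shows that (4.1) holds for $\rho_0^n$ and the $\tilde b_j$, and that
$$\|P_n(\rho_0^n)-P_n(\rho_\infty^n)\|_2\le E+1,\qquad \int_{B_R}|\rho_0^n-\rho_0|(1+|u_0^n|)\le\frac1n.$$
Thus $(\rho_0^n,\rho_0^nu_0^n)\to(\rho_0,\rho_0u_0)$ in $L^1_{\rm loc}$.

For $j\le n$, (4.1) gives $\mathcal K^n(2^{-j})\le2\omega_j$. For $j>n$,
$$\mathcal K^n(2^{-j})\le2^{-j}\|\nabla\tilde b_n\|_2\le2\cdot2^{n-j}\omega_n\le2\omega_j .$$
Hence $c_j^n\le3c_j$ for all $j$ and $n$, so (1.6) holds. By Lemma 9, the corresponding smooth solutions $(\rho^n,u^n)$ exist on $[0,T]$ and satisfy the estimates of Lemma 7 uniformly.

### 4.2. Passage to the limit

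The argument below uses only the following facts: the uniform estimates of Lemmas 7 and 9, condition (1.6), the $L^1_{\rm loc}$ convergence of the data, $\rho^n_\infty\to\rho_\infty$, and the uniform convergence $P_n\to P$ on $[0,2\bar\rho]$. We pass to subsequences freely, and assume $\rho_0^n\to\rho_0$ a.e.

*Velocity.* Let $\delta>0$. Then $u^n$ is bounded in $L^\infty(\delta,T;W^{1,6})$, and $\partial_tu^n=\dot u^n-u^n\cdot\nabla u^n$ is bounded in $L^2(\delta,T;L^6)$. So $u^n\to u$ locally uniformly on $(0,T]\times\mathbb R^3$. Since $\|u^n\|_6\le Ct^{-1/4}$ and $\|u^n\|_\infty\le Ct^{-1/2}$, the convergence also holds in $L^2(0,T;L^2_{\rm loc})$ and in $L^1(0,T;L^\infty_{\rm loc})$.

By Fatou's lemma, $u\in L^2_tD_0^1$, and $u$ satisfies (1.3) with $\alpha=\liminf_n\alpha_n$. Hence $u$ satisfies (2.3) and has a flow $X$ of homeomorphisms. By Osgood's lemma, the flows $X^n$ converge to $X$ locally uniformly.

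*Effective flux.* Put $\Phi^n=\nu\operatorname{div}u^n-\Pi^n=\nu\operatorname{tr}H^n$. By (1.8) and (1.5), it is bounded in $L^\infty(\delta,T;H^1)\cap L^2(\delta,T;W^{1,6})$. Moreover
$$\partial_t\Phi^n=\nu\operatorname{div}\dot u^n-\nu\operatorname{tr}(\nabla u^n\nabla u^n)-\dot\Pi^n-u^n\cdot\nabla\Phi^n$$
is bounded in $L^2(\delta,T;L^2)$. The Aubin–Lions lemma gives $\Phi^n\to\Phi$ in $L^2(\delta,T;C(\overline{B_R}))$ for all $\delta$ and $R$.

By (3.3) and (1.6), $\int_0^\delta\|\Phi^n\|_\infty\,dt\to0$ as $\delta\to0$, uniformly in $n$. Consequently, for every $y$,
$$\Phi^n(\cdot,X^n(\cdot,y))\to\Phi(\cdot,X(\cdot,y))\quad\text{in }L^1(0,T).$$

*Density.* The functions $\varrho^n=\rho^n\circ X^n$ and $J^n=\det\nabla X^n$ satisfy
$$\partial_t\varrho^n=-\varrho^nd^n,\qquad\partial_tJ^n=J^nd^n,\qquad \nu d^n=\Phi^n\circ X^n+P_n(\varrho^n)-P_n(\rho^n_\infty).$$
The $P_n$ are uniformly Lipschitz. By Gronwall's lemma, $\varrho^n\to\varrho$, and then $J^n\to J$, uniformly in $t$ for a.e. $y$. The limits satisfy $\varrho J=\rho_0$ and $\frac23\le J\le\frac32$.

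For $\phi\in C_c(\mathbb R^3)$, $k\in\{0,1,2\}$ and every $t$,
$$\int(\rho^n)^k\phi\,dx=\int(\varrho^n)^k\,(\phi\circ X^n)\,J^n\,dy\longrightarrow\int\varrho^k\,(\phi\circ X)\,J\,dy.$$
The case $k=0$ is the change of variables formula for $X$. Define $\rho=\varrho\circ X^{-1}$. The cases $k=1,2$ then say that $\rho^n\rightharpoonup\rho$ and $(\rho^n)^2\rightharpoonup\rho^2$. Thus $\rho^n\to\rho$ strongly in $L^2_{\rm loc}$, for each $t$ and in space-time.

*Conclusion.* These convergences allow us to pass to the limit in the weak form of (1.1), including the initial data. We also have $\dot u^n\rightharpoonup\dot u$ and $\sqrt{\rho^n}\,\dot u^n\rightharpoonup\sqrt\rho\,\dot u$ in $L^2(\delta,T;L^6)$. The bounds on $\Pi$ and $\operatorname{div}u$ pass to the limit by lower semicontinuity, so the limit is admissible. By Theorem 1 it is unique, and the whole sequence converges.

For the sequence of §4.1 we have $c_j^n\le3c_j$, so lower semicontinuity also gives (1.5). This proves (a).

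For (b), apply the construction above to each $(\rho_0^n,u_0^n)$. Choose a smooth approximation, with $\delta\le1/n$, whose density and momentum data are within $1/n$ in $L^1(B_n)$, and whose solution is within $1/n$ of $(\rho^n,u^n)$ in $L^2((0,T)\times B_n)$. Its coefficients $c_j$ are at most $3c_j^n$. This diagonal sequence therefore has all the properties listed at the start of §4.2. It converges to $(\rho,u)$, and hence so does $(\rho^n,u^n)$. ∎

## 5. The corollaries and sharpness

**Proof of Corollary 3.** By (1.4), $c_j\le2^{-j/2}(1+\|\nabla u_0\|_2)$. This gives the lower bound on $T$.

The solution of [10] satisfies $\nabla u\in L^\infty_tL^2$ and $\sqrt t\,\nabla^2u\in L^2_tL^q$. Hence $\|\nabla u\|_\infty\le C\|\nabla^2u\|_q^{\theta}$ with $\theta=\frac{3q}{5q-6}<1$. It is therefore admissible, with $\alpha=\|\nabla u\|_2+\|\nabla u\|_\infty$, and Theorem 1 identifies it with our solution.

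For the last assertion, use $\tilde\rho=\rho_\infty+\chi_R(\rho_0-\rho_\infty)$ in §4.1. This is allowed for large $R$, because $\|P(\tilde\rho)-P(\rho_0)\|_2\to0$. Then $\nabla\rho_0^n$ is bounded in $L^2\cap L^q$. For $2\le p\le q$, put $\vartheta=\frac32-\frac3p<1$. By (1.5),
$$\int_{I_j}\|\rho^n\dot u^n\|_p\,dt\le C\int_{I_j}\|\sqrt{\rho^n}\,\dot u^n\|_2^{1-\vartheta}\|\nabla\dot u^n\|_2^{\vartheta}\,dt\le C(1+\|\nabla u_0\|_2)\,2^{-j(1-\vartheta)},$$
which is summable in $j$. Now (3.10), first with $p=q$ and then with $p=2$, bounds $\nabla\rho^n$ in $L^\infty(0,T;L^2\cap L^q)$ uniformly in $n$. ∎

**Proof of Corollary 4.** The density is bounded and has constant positive mass. Poincaré's inequality therefore gives $\|\dot u\|_6\le C(\|\sqrt\rho\,\dot u\|_2+\|\nabla\dot u\|_2)$. By (1.9), $t^{1/4}\|H\|_\infty\in L^2(0,T)$, so
$$\int_0^T\big(\|H\|_\infty+t\|H\|_\infty^2\big)\,dt<\infty.$$
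By (1.8) and (1.9) the solution is admissible, and Theorem 1 applies. ∎

**Proof of Proposition 5.** We may assume $r\le2$. Choose $\theta\in(1/r,1)$. Let $\varphi$ be a real Schwartz function with $\varphi(0)=1$ whose Fourier transform is supported in an annulus. Put
$$\psi_n(x)=n^{-\theta}\sum_{l=1}^n\varphi(2^lx),\qquad u_0^n=\nabla\psi_n,\qquad\rho_0=\rho_\infty=1.$$
Then $\|u_0^n\|_{B^{1/2}_{2,r}}\le Cn^{1/r-\theta}\to0$, while $\psi_n(0)=n^{1-\theta}\to\infty$. By (1.4), $\sum_j(k_j^n)^2\to0$.

Fix $\bar\rho\ge1$, and then any sufficiently large $N$. Let $T=4^{-N}$. We claim that for all large $n$, the density exceeds $2\bar\rho$ at some time in $[0,T]$ within its smooth lifespan. The proposition follows from this claim by a diagonal choice with $\bar\rho,N\to\infty$.

Suppose the claim fails for some large $n$, and drop $n$ from the notation for the solution. By (3.3) and (3.9), as long as (3.1) holds,
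$$\int\|\nabla u\|_3^2\,dt\le C\sum_{j\ge N}(c_j^n)^2\le\tfrac12 .$$
By continuity and Lemma 8, the solution is smooth on $[0,T]$, and Lemma 7 applies there.

Let $\psi=\Delta^{-1}\operatorname{div}(\rho u)$ and $R_{ik}=\partial_i\partial_k\Delta^{-1}$. Then $\psi|_{t=0}=\psi_n$, and (1.1) gives
$$D_t(\nu\log\rho+\psi)=-\Pi+\sum_{i,k}[u_k,R_{ik}](\rho u_i). \tag{5.1}$$
The commutator is bounded pointwise by
$$C\int\frac{|u(x)-u(x')|}{|x-x'|^3}\,|u(x')|\,dx'.$$
Split the integral at $|x-x'|=s$, and use $|u(x)-u(x')|\le C\|\nabla u\|_6|x-x'|^{1/2}$ in the near part. This gives the bound
$$C\|u\|_\infty\big(s^{1/2}\|\nabla u\|_6+s^{-1/2}\|u\|_6\big).$$
After optimizing in $s$ and using (3.9), it is at most $C\|\nabla u\|_2\|\nabla u\|_6$. By (3.3), the right side of (5.1) is therefore bounded in $L^1(0,T;L^\infty)$, independently of $n$.

By (3.6) and (1.5), $\rho u(T)$ is bounded in $L^2\cap L^6$ independently of $n$. Hence, by (1.9), so is $\|\psi(T)\|_\infty$. Integrating (5.1) along the trajectory that starts at the origin gives
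$$\nu\log(2\bar\rho)\ \ge\ \nu\log\rho(T,X(T,0))\ \ge\ n^{1-\theta}-C(\bar\rho,T).$$
This is impossible for large $n$, which proves the claim. ∎
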